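# Hankel inequalities for Grauert tubes: all dimensions, algebraicity, and the classification of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aguilar characterized the real analytic surfaces whose adapted complex structure exists up to radius $R$ by an infinite sequence of curvature inequalities. We extend the criterion to every dimension and remove the analyticity hypothesis. We then solve the inequalities completely for closed surfaces and $R=\infty$. Along the way we prove Burns' conjecture that every entire Grauert tube over a closed manifold is affine algebraic.

## 1. Introduction

Let $(M,g)$ be a connected complete Riemannian manifold of dimension $n$, with unit tangent bundle $SM$. For $v\in TM$, let $\gamma_v$ be the geodesic with $\dot\gamma_v(0)=v$, and put
$$\psi_v(x+iy)=y\,\dot\gamma_v(x).$$
A smooth complex structure on $T^RM=\{|v|<R\}$ is *adapted* if every $\psi_v$ is holomorphic [LS, GS]. If one exists for $R=\infty$, the tube is called *entire*.

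Let $\mathsf R_v(t)$ be the Jacobi operator along $\gamma_v$, written in a parallel orthonormal frame. Let $A_v,B_v$ be the matrix solutions of $V''+\mathsf R_vV=0$ with initial data $(I,0)$ and $(0,I)$, and put $h_v=A_v^{-1}B_v$. Set
$$\kappa_R(w)=-\frac R\pi\log\Big(1-\frac{\pi w}R\Big),\qquad \kappa_\infty(w)=w.$$
For $v\in SM$, let $\sum_{k\ge1}c_kw^k$ be the formal Taylor series of $h_v\circ\kappa_R$, and define the block Hankel matrices
$$H_N^R(v)=(c_{i+j-1})_{i,j=1}^N.$$
Their entries are universal polynomials in $\pi/R$, the curvature and its covariant derivatives. If $n=2$, then $h_v=\operatorname{diag}(t,h_v^\perp)$, and we write $d_N^R(v)$ for the Hankel determinants formed from $h_v^\perp$.

### Previous results

* Lempert and Szőke [LS] proved that sectional curvature $\ge-\pi^2/4R^2$ is necessary for the adapted structure to exist on $T^RM$. This is the condition $H_2^R\ge0$.
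* Aguilar [A1, Theorem 2] proved that, for a **real analytic surface**, the structure exists on $T^RM$ if and only if all $d_N^R\ge0$. He left higher dimensions open. As noted in [ABI], the inequalities are very difficult to interpret in examples.
* Szőke [Sz] showed that the metrics of revolution on $S^2$ with entire tube are, up to scale,
$$g_c=dr^2+\frac{\sin^2r}{1+c\sin^2r}\,d\phi^2,\qquad c\ge0.$$
Liouville metrics were treated in [A2] and Zoll metrics in [BL]. I know of no classification without such an extra hypothesis.
* Burns [B] conjectured in 1982 that entire tubes over closed manifolds are affine. The proof proposed in [AB] has a gap (see [T, So]). The Zoll case is in [BL]. The best general result is Song's 2026 theorem [So] that the tube is affine after removing a hypersurface.

### New results

**Theorem 1.** *Let $(M,g)$ be a complete $C^\infty$ Riemannian manifold of any dimension, and let $0<R\le\infty$. The adapted complex structure exists on $T^RM$ if and only if $H_N^R(v)$ is positive semidefinite for all $N\ge1$ and $v\in SM$. In that case $g$ is real analytic in a suitable atlas. For $n=2$, the condition is equivalent to $d_N^R(v)\ge0$ for all $N$ and $v$.*

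**Theorem 2.** *A smooth closed connected surface satisfies these inequalities with $R=\infty$ if and only if it is flat or, up to scale, isometric to $(S^2,g_c)$ or its antipodal quotient for some $c\ge0$.*

**Theorem 3.** *If a smooth closed manifold of any dimension satisfies these inequalities with $R=\infty$, then its tube $TM$ is biholomorphic to an affine algebraic variety. Thus Burns' conjecture holds.*

Several ideas are borrowed. The use of Loewner's theorem is from [A1], and continuing the vertical distribution to imaginary time is from [HK]. Extending the metric to the tube in order to apply Demailly's criterion [De] is from [AB, So]. Our use of conjugation on cohomology follows [T], and the study of the boundary divisor follows [M, Ra]. The main new steps are the algebraization across Song's hypersurface (§4) and Lemma 8.

## 2. Proof of Theorem 1

The Wronskian identities give
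$$h_v^T=h_v,\qquad h_v'=(A_v^TA_v)^{-1}.\tag{1}$$
Let $I_v$ be the maximal interval about $0$ on which $A_v$ is invertible. We show that both conditions of the theorem are equivalent to the following.

**(P)** For each $v\in SM$, $h_v$ extends holomorphically to $\{0<|\operatorname{Im}z|<R\}\cup I_v$, and $\operatorname{Im}h_v(z)>0$ when $\operatorname{Im}z>0$.

Tangent vectors to $TM$ will be written as pairs (horizontal, vertical).

**Existence implies (P).** We recall the argument of [LS]. Varying $\gamma_v$ with a Jacobi field $V$ varies $\psi_v$ with the field
$$\tilde V(x+iy)=(V(x),\,yV'(x)).$$
Its $(1,0)$ part is holomorphic, being a variation of holomorphic maps. Taking $V=A_ve$ and $V=B_ve$ defines holomorphic families of linear maps $\xi(z),\eta(z):\mathbb C^n\to T^{1,0}_{\psi_v(z)}$.

The zero section is totally real. So $\xi(t)$ is invertible for real $t$ whenever $A_v(t)$ is, and $\xi^{-1}\eta$ extends $h_v$ meromorphically to the strip.

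Suppose that $\operatorname{Im}z>0$, that $\xi(z)$ is invertible, and that $\operatorname{Im}h_v(z)e=0$ for a real vector $e$. Then $V=B_ve-A_v\operatorname{Re}h_v(z)e$ has $\tilde V(z)=0$, so $V=0$ and $e=0$. Since $h_v(z)=zI+O(z^2)$, connectedness gives $\operatorname{Im}h_v>0$ off a discrete subset of the upper strip. This excludes poles there and proves (P).

For later use, note that $\xi(z)$ is invertible at every nonreal $z$, because the images of $\xi$ and $\eta=\xi h_v$ together span $T^{1,0}$.

**(P) implies the inequalities.** The Nevanlinna representation and polarization give
$$h_v(\kappa_R(w))=\int\frac{w\,d\mu_v(s)}{1-sw},\tag{2}$$
where $\mu_v$ is a positive matrix measure of total mass $I$. It is supported in $[-1/\epsilon,1/\epsilon]$ whenever $\kappa_R((-\epsilon,\epsilon))\subset I_v$. Thus $c_k=\int s^{k-1}d\mu_v$, and $H_N^R(v)\ge0$.

**The inequalities imply (P).** Call a smooth matrix kernel $Q(s,t)$ *positive at $x$* if all the block matrices $(\partial_s^i\partial_t^jQ(x,x))_{0\le i,j<N}$ are positive semidefinite. By the Leibniz and chain rules, this property is preserved by $Q\mapsto T(s)Q(s,t)T(t)^T$ and by a common reparametrization of $s$ and $t$.

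Put $w=\kappa_R^{-1}$. The inequalities at $v$ say that
$$L_v(s,t)=\frac{h_v(s)-h_v(t)}{w(s)-w(t)}$$
is positive at $0$. With $a=\pi/2R$ and $T(s)=e^{as}A_v(s)^{-1}$, we have $L_v=T(s)Q_vT(t)^T$, where
$$Q_v(s,t)=\frac{B_v(s)A_v(t)^T-A_v(s)B_v(t)^T}{a^{-1}\sinh a(s-t)}.$$
For $a=0$ the denominator is $s-t$. The numerator is the solution of the Jacobi equation with data $(0,I)$ at $s=t$. Hence $Q_{\dot\gamma_v(x)}(s,t)=Q_v(x+s,x+t)$, and $L_v$ is positive at every point of $I_v$.

Loewner's theorem, in its local form [Do], concerns a smooth real function $F$ on an open interval. If all the matrices $\big(F^{(i+j-1)}/(i+j-1)!\big)_{i,j=1}^N$ are positive semidefinite at every point, then $F$ is analytic and continues to the upper half-plane with $\operatorname{Im}F\ge0$. Apply this to the nonconstant functions $\langle(h_v\circ\kappa_R)e,e\rangle$ and polarize. This gives (P).

**(P) implies existence.** We first show that $h_v(i)$ is smooth in $v\in T^RM$. We have $h_{\lambda v}(z)=\lambda^{-1}h_v(\lambda z)$ and $h_0(z)=zI$. Take a small coordinate ball $U\Subset T^RM$ and $r>1$ with $r|v|<R$ on $U$.

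Formula (2), with $r$ in place of $R$, shows that the functions $h_v$, $v\in U$, are locally uniformly bounded on a fixed domain $\Omega$ containing $0$ and $i$. By Vitali's theorem they depend continuously on $v$. For $\chi\in C_c^\infty(U)$ put
$$F_\zeta(z)=\int\chi(v)h_v(z)e^{-iv\cdot\zeta}\,dv.$$
These functions are holomorphic and locally bounded on $\Omega$, uniformly in $\zeta\in\mathbb R^{2n}$. On a short real segment they are $O(|\zeta|^{-m})$ for every $m$, because $g$ is smooth. By the two-constants theorem, on each compact subset of $\Omega$ they are $O(|\zeta|^{-m\vartheta})$, with $\vartheta>0$ independent of $m$. Fourier inversion shows that $h_v(z)$ is smooth, with $v$-derivatives holomorphic in $z$.

Let $P(z)$ be the bundle with fibres $\{(-h_v(z)e,e):e\in\mathbb C^n\}$. For small real $z$, it is the complexified kernel of the differential of $v\mapsto\gamma_v(z)$, so it is involutive. Involutivity is the vanishing of expressions holomorphic in $z$, so $P(i)$ is involutive too.

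Since $\operatorname{Im}h_v(i)>0$, we have $P(i)\cap\overline{P(i)}=0$. By the Newlander–Nirenberg theorem, $P(i)$ is the bundle $T^{0,1}$ of a complex structure on $T^RM$. It is adapted, because $h_v(i)v=iv$ gives
$$d\psi_v(\partial_x+i\partial_y)=(\dot\gamma_v,i\dot\gamma_v)\in P(i).$$

Finally, Lempert's theorem ([L1, Theorem 1.5], [L2, Theorem 2.5]) says that a smooth metric with an adapted complex structure is analytic for the analytic structure that $M$ inherits from the tube.

**Determinants when $n=2$.** The tangential block of $H_N^R$ is always semidefinite. Suppose that all $d_N^R\ge0$. The changes of kernel above act by triangular congruences. Hence the Hankel determinants $d_N(w)$ of $F=h_v^\perp\circ\kappa_R$ are nonnegative at all $w$ near $0$. By continuity, it suffices to find in each subinterval a point where all Hankel matrices of $F$ are semidefinite.

If no $d_N$ vanishes on a smaller interval, Baire's theorem gives a point where all $d_N>0$. Otherwise, shrink the interval so that $d_1,\dots,d_{N-1}>0$ and $d_N\equiv0$ for some $N\ge2$. The last equation is an ODE solvable for $F^{(2N-1)}$.

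Since $d_{N-1}\ne0$, some rational function of degree at most $N-1$ has the same $(2N-2)$-jet as $F$ at a given point. By Kronecker's theorem its Hankel matrices have rank at most $N-1$. It therefore solves the same ODE, and equals $F$ near that point. So the Hankel matrices of $F$ have rank at most $N-1$ and a positive definite leading block of that size. They are semidefinite. ∎

## 3. Estimates on an entire tube

From now on $M$ is closed and $X=TM$ is entire. Put $u(v)=|v|$ and $\sigma(v)=-v$. We use the following facts from [LS]:

* $\sigma$ is antiholomorphic.
* $u$ is plurisubharmonic, and $(dd^cu)^n=0$ off $M$.
* $dd^cu^2$ is a Kähler form, and is a constant multiple of the canonical symplectic form.

In particular $\varphi=\sqrt{1+u^2}$ is a strictly plurisubharmonic exhaustion, and $X$ is Stein.

Norms and the volume $dV$ refer to the Sasaki metric. We write $F\lesssim F'$ if $F\le C(1+u)^NF'$ for some $C,N$.

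By compactness, the measures in (2), with $R=\infty$, are supported in a fixed interval $[-b,b]$. For $v\in SM$ and $y>0$ it follows that
$$\|h_v(iy)\|\le y,\qquad \operatorname{Im}h_v(iy)\ge\frac{y}{1+b^2y^2},\qquad\|h_v'(iy)\|\le1.\tag{3}$$
At $yv$ we have $T^{0,1}=\{(-h_v(iy)e,ye)\}$. So the complex structure satisfies $\|J\|\lesssim1$, and the Kähler and Sasaki metrics are comparable up to powers of $1+u$. Moreover, the vertical part of a $(1,0)$-covector is no longer than its horizontal part.

For real $t$ with $A_v(t)$ invertible, $h_v$ is analytic and real near $t$. Then (2) gives $h_v'(t)\ge(1+b|t|)^{-2}$. By (1) and continuity,
$$\|A_v(t)\|\le1+b|t|\qquad(t\in\mathbb R).\tag{4}$$

**Lemma 4** (compare [So]). *The dual metric extends to a holomorphic section $G$ of $S^2T^{1,0}X$, and $|G(\alpha,\beta)|\le|\alpha||\beta|$.*

*Proof.* At $\psi_v(z)$ define $G(\alpha,\beta)=(\alpha\xi)\,h_v'\,(\beta\xi)^T$. By (1), this is the dual metric on the real axis. Hence it has no poles, does not depend on the parametrization of the geodesic, and agrees near $M$ with the local holomorphic extension of the dual metric. So $G$ is smooth on $X$ and holomorphic along each $\psi_v$. The bound follows from (3), since $\alpha\xi(iy)$ is the horizontal part of $\alpha$.

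Let $f\in\mathcal O(X)$ and $F=G(df,df)$. Each $dF(\tilde V(z))$ is holomorphic in $z$, being a variation of holomorphic functions. For $\operatorname{Im}z>0$, the vectors $\tilde B_v(z)e-\tilde A_v(z)h_v(z)e$ span $T^{0,1}$. The value of $dF$ on them is holomorphic in $z$ and vanishes near $0$, so it vanishes identically. Thus $F$ is holomorphic. Since $X$ is Stein, so is $G$. ∎

We use the Phragmén–Lindelöf principle in the following form.

**(PL)** If $F$ is entire of exponential type at most $k$ and $|F(t)|\le C|t+i|^m$ on $\mathbb R$, then $|F(z)|\le C|z+i|^me^{k\operatorname{Im}z}$ in the upper half-plane. The symmetric bound holds in the lower half-plane.

Let $\mathcal P_k=\{f\in\mathcal O(X):f=O(e^{ku})\}$, and let $\mathcal P$ be the ring $\bigcup_k\mathcal P_k$.

**Lemma 5.**

1. *$\mathcal P$ has transcendence degree at most $n$.*
2. *If $f\in\mathcal P_k$, then $|df\circ\xi(z)|\le C(1+|z|)e^{k|\operatorname{Im}z|}$ uniformly in $v\in SM$. In particular $|df|\lesssim e^{ku}$.*
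3. *If $f\in\mathcal O(X)$ and $\int|f|e^{-ku}dV<\infty$, with $k\ge0$, then $f\in\mathcal P_k$.*
4. *If $f\in\mathcal P$ and $\epsilon>0$, then $\displaystyle\int\frac{|df|^2}{1+|f|^2}\,e^{-\epsilon u}\,dV<\infty$.*

*Proof.* (1) For $f\in\mathcal P_k$, Bernstein's inequality on each geodesic shows that $f|_M$ is Lipschitz with constant $k\max_M|f|$. So $f$ is determined by its values on a $1/(2k)$-net in $M$. Hence $\dim\mathcal P_k=O(k^n)$, which excludes $n+1$ algebraically independent elements.

(2) Let $v_s$ be parallel along a unit-speed curve, with $v_0=v$. By (4), the function $(f\circ\psi_{v_s}-f\circ\psi_v)/s$ is bounded by $C(1+|t|)$ on $\mathbb R$. Apply (PL) and let $s\to0$.

(3) The function $v\mapsto\int_{\mathbb R}|f(yv)|e^{-k|y|}dy$ is integrable on $SM$. The geodesic flow preserves volume, so for almost every $v$,
$$\iint|f(\psi_v(x+iy))|\,\frac{e^{-k|y|}}{1+x^2}\,dx\,dy<\infty.$$
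The mean value inequality gives $|f\circ\psi_v|\le C_v(1+x^2)e^{k|y|}$. By (PL), $|f\circ\psi_v|\le e^{k|y|}\max_M|f|$. By continuity this holds for every $v$.

(4) Put $p=\log(1+|f|^2)$, so that $p=O(1+u)$. In the Kähler metric,
$$\Delta(p+p^2)\ge\frac{|\partial f|^2}{1+|f|^2}.$$
Multiply by $\chi(u^2/y^2)$, with $\chi$ a fixed cutoff, and integrate by parts. Since $\Delta u^2$ is constant and $|du^2|\lesssim1$, the integral of the right side over $\{u\le y\}$ grows at most polynomially in $y$. ∎

## 4. Algebraization and proof of Theorem 3

**Proposition 6.** *$X$ is a smooth quasi-projective variety with function field $\operatorname{Frac}\mathcal P$. The tensor $G$ and the elements of $\mathcal P$ are regular, and $\sigma$ is a real structure. There is a tuple $\Phi$ of rational functions such that, on a dense open set,*
$$e^u\le C(1+|\Phi|)^N.\tag{5}$$

*Proof.* We work with $n$-forms, for which $L^2$ estimates need no Ricci bound. Let $\mathcal K_k$ be the space of holomorphic $n$-forms with
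$$\|s\|_k^2=\int|s\wedge\bar s|\,e^{-ku}<\infty,$$
and put $\mathcal K=\bigcup_k\mathcal K_k$. This is a $\mathcal P$-module. Apply Hörmander's theorem on the Stein manifold $X$, with weight $k\varphi$ plus compactly supported logarithmic poles. It shows that $\mathcal K$ realizes arbitrary $1$-jets at any finite set of points.

The determinant $\det G$ is a nonzero section of $K_X^{-2}$. Put $[s,s']=(\det G)(s\otimes s')$. By Lemmas 4 and 5(3), $[\mathcal K_k,\mathcal K_k]\subset\mathcal P_{k+1}$. In particular, each $\mathcal K_k$ is finite-dimensional.

Ratios $s/s'=[s,s']/[s',s']$ provide local coordinates. So there is $f=(f_1,\dots,f_n)\in\mathcal P^n$ with
$$\theta=df_1\wedge\dots\wedge df_n\not\equiv0.$$
By Lemma 5(2), $\theta\in\mathcal K$. Put $\delta=[\theta,\theta]$ and $X^\circ=\{\delta\ne0\}$.

*Step 1: $X^\circ$ is affine.* We use the Ohsawa–Takegoshi theorem [OT]. Let $S$ be a Stein manifold, $\tau$ a plurisubharmonic function, and $q\in\mathcal O(S)$ with $dq\ne0$ on $\{q=0\}$. For each holomorphic top form $\alpha$ on $\{q=0\}$, there is a holomorphic top form $s$ on $S$, equal to $\alpha\wedge dq$ along $\{q=0\}$, such that
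$$\int_S\frac{|s\wedge\bar s|\,e^{-\tau}}{(1+|q|^2)^2}\le C\int_{q=0}|\alpha\wedge\bar\alpha|\,e^{-\tau}.$$
The constant $C$ is universal.

Fix $p\in X^\circ$. Apply this theorem successively along the flag
$$S_j=\{x\in X^\circ:f_l(x)=f_l(p)\text{ for }l>j\},$$
starting from the indicator function of $p$ on the discrete set $S_0$. We obtain an $n$-form $s$ on $X^\circ$ with $s/\theta=1$ at $p$, with $s=0$ on the rest of $S_0$, and with
$$\int|s\wedge\bar s|\,e^{-u}\prod_l(1+|f_l-f_l(p)|^2)^{-2}\le Ce^{-u(p)}.$$
Being locally $L^2$ on $X$, the form $s$ extends holomorphically to $X$. Since $1+|f_l-f_l(p)|^2\le2(1+|f_l|^2)(1+|f_l(p)|^2)$, there are $k,C$ independent of $p$ with
$$\|s\|_k^2\le C(1+|f(p)|^2)^{2n}e^{-u(p)}.$$
Let $s_1,\dots,s_m$ be an orthonormal basis of $\mathcal K_k$. It follows that the functions $s_j/\theta$ separate the points of each fibre of $f|_{X^\circ}$, and that
$$e^u\le C(1+|f|^2)^{2n}\sum_j|s_j/\theta|^2\quad\text{on }X^\circ.$$
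Thus $\Phi=(f,1/\delta,s_1/\theta,\dots,s_m/\theta)$ satisfies (5) and is a proper holomorphic embedding of $X^\circ$.

The components of $\Phi$ lie in $\mathcal P[1/\delta]$. By Lemma 5(1), the Zariski closure of the image is irreducible of dimension $n$. It is then analytically irreducible, so it equals the image. Hence $X^\circ$ is a smooth affine variety.

For $F\in\mathcal P$, the same argument applied to $(\Phi,F)$ shows that $F$ has algebraic graph, so $F$ is regular on $X^\circ$. Every $s=[s,\theta]\theta/\delta$ in $\mathcal K$ is then regular there. So is $G$, because $G(df_i,df_j)\in\mathcal P$.

*Step 2: crossing $\{\delta=0\}$.* Let $E\subset\mathcal K$ be a finite-dimensional subspace containing $\theta$, $\delta\theta$, the $f_j\theta$ and the $s_j$. Let $X_E\supset X^\circ$ be the open set where $E$ generates $1$-jets. Its complement $\Sigma_E$ is analytic.

The linear system $E$ immerses $X_E$ in projective space and embeds $X^\circ$ algebraically. Lift this map to $\Psi:X_E\to Y_E$, where $Y_E$ is the normalization of the closure of the image. The map $\Psi$ is locally injective, hence open. It is injective on a dense open set, hence injective. By normality it is an open embedding into $Y_E^{\rm reg}$.

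We claim that its image is Zariski open. The set $X_E$ is a finite union of nonempty sets
$$X'=\{j^1t_0\wedge\dots\wedge j^1t_n\ne0\},\qquad t_i\in E.$$
Each $X'$ is the complement of a divisor in $X$, so it is Stein. Also $O=\Psi(X'\cap X^\circ)$ is a nonempty Zariski open set.

Let $T$ be the union of the irreducible components of $Y_E^{\rm reg}\setminus O$ that miss $\Psi(X')$. By Hartogs' theorems, a holomorphic function that extends across an open piece of an irreducible hypersurface extends across all of it, and sets of codimension at least two are removable. So every holomorphic function on $\Psi(X')$ extends to $Y_E^{\rm reg}\setminus T$. Holomorphic convexity of $X'$ forces $\Psi(X')=Y_E^{\rm reg}\setminus T$. This proves the claim.

Thus $X_E$ is quasi-projective, and $H_c^*(X_E;\mathbb R)$ is finite-dimensional. The same is true of $H_c^*(X;\mathbb R)$, and hence of $H_c^*(\Sigma_E;\mathbb R)$. If $d=\dim\Sigma_E$, then $\dim H_c^{2d}(\Sigma_E;\mathbb R)$ is the number of $d$-dimensional components of $\Sigma_E$. That number is therefore finite.

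Enlarge $E$ so that it generates $1$-jets at one point of each such component. This lowers $\dim\Sigma_E$. After at most $n$ steps, $X_E=X$.

Finally, rational holomorphic maps and tensors on a smooth variety are regular. This applies to $\mathcal P$ and $G$. It also shows that $\sigma$ is antiregular, since $F\mapsto\overline{F\circ\sigma}$ preserves $\mathcal P$. ∎

By resolution of singularities over $\mathbb R$, write $X=Y\setminus D$, where $Y$ is smooth and projective, $D$ is a simple normal crossing divisor, and $\sigma$ extends to $Y$. We record two facts:
$$D(\mathbb R)=\emptyset,\qquad H^1(Y;\mathbb C)=0.\tag{6}$$
The first holds because $M=X(\mathbb R)$ is both compact and dense in $Y(\mathbb R)$. For the second, $H^1(Y)$ injects into $H^1(X)=H^1(M)$, where $\sigma^*$ is the identity. But $\sigma^*$ interchanges $H^{1,0}(Y)$ and $H^{0,1}(Y)$.

**Proof of Theorem 3.** The bundle $K_X|_M$ is the complexification of a real line bundle, so $2c_1(K_X)=0$. The kernel of $H^2(Y;\mathbb Z)\to H^2(X;\mathbb Z)$ is generated by the components of $D$. By (6), $\operatorname{Pic}Y$ injects into $H^2(Y;\mathbb Z)$. Hence $K_X^2$ has a nowhere vanishing regular section
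$$\nu=(F_1/F_2)\,\theta^2,\qquad F_1,F_2\in\mathcal P.$$

We bound $\nu$ from below. For $v\in SM$, consider the entire function
$$q_v(z)=\nu\big((\xi(z)e_1\wedge\dots\wedge\xi(z)e_n)^{\otimes2}\big).$$
It has no nonreal zeros, and $|q_v(t)|\le C|t+i|^{2n}$ on $\mathbb R$ by (4).

Suppose that $F_2(\gamma_v(0))\ne0$. By Lemma 5(2), $q_v$ is a quotient of entire functions whose exponential types are bounded independently of $v$. The standard estimates for the Nevanlinna characteristic of a quotient then bound the type of $q_v$ by a fixed $k$. By (PL), and continuity in $v$,
$$p_v(z)=\log\big(2C|z+i|^{2n}e^{k\operatorname{Im}z}\big)-\log|q_v(z)|$$
is positive and harmonic on the upper half-plane for every $v\in SM$.

Harnack's inequality gives $p_v(iy)\le y\,p_v(i)$ for $y\ge1$, and $p_v(i)$ is bounded on $SM$. Since $\xi(iy)$ is the $(1,0)$ part of the horizontal lift,
$$\log|\nu|\ge-C(1+u).\tag{7}$$

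Demailly's criterion [De, Theorem 9.1] states that a connected complex $n$-manifold with finite-dimensional cohomology is affine if it has:

* a smooth strictly plurisubharmonic exhaustion $\varphi$ with $\int(dd^c\varphi)^n<\infty$;
* a continuous function $\tau\le C\varphi+C'$ with $\operatorname{Ric}\beta+i\partial\bar\partial\tau\ge0$, where $\beta=dd^ce^\varphi$.

Take $\varphi=\sqrt{1+u^2}$. By Stokes' theorem,
$$\int_{u<y}(dd^c\varphi)^n=\Big(\frac y{\sqrt{1+y^2}}\Big)^n\int_{u=y}d^cu\wedge(dd^cu)^{n-1}.$$
The last integral is independent of $y$, because $(dd^cu)^n=0$. Next take the smooth function $\tau=-\log|\nu|_\beta$. Then $\operatorname{Ric}\beta+i\partial\bar\partial\tau=0$. Since $\beta\lesssim e^u\,dd^cu^2$, inequality (7) gives $\tau\le C\varphi+C'$. ∎

## 5. Proof of Theorem 2

Flat metrics satisfy the inequalities, since $h_v(t)=tI$. Any solution has nonnegative curvature, so by Gauss–Bonnet a nonflat solution is covered by $S^2$. The inequalities are local. We may therefore assume for now that $M=S^2$ has an entire tube, and keep the notation of §4.

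### The divisor at infinity

**Lemma 7.** *We have $D=D_0+T+\bar T$, where $D_0$ is a $\sigma$-invariant smooth rational curve, and $T$ and $\bar T=\sigma T$ are disjoint and negative definite (possibly empty). There is an effective integral divisor $Z$ supported on $T$ such that $W=D_0+Z+\bar Z$ is nef, is orthogonal to every component of $T+\bar T$, and satisfies $W^2=W\cdot D_0=2$.*

*Proof.* The end of $X$ is $\mathbb{RP}^3\times\mathbb R$. So the boundary of a regular neighbourhood of $D$ is connected and has first homology $\mathbb Z/2$. By the standard computation for plumbed manifolds [M], $D$ is a tree of rational curves whose intersection matrix has determinant $\pm2$.

If $D$ has $r$ components, then $\chi(Y)=r+3$, so $b_2(Y)=r+1$ by (6). The orthogonal complement of these components is spanned by the totally real sphere $M$, with $M^2=-2$. By the Hodge index theorem, the components of $D$ span a lattice of signature $(1,r-1)$.

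Since $D(\mathbb R)=\emptyset$, $\sigma$ preserves no edge of the dual tree. It therefore fixes exactly one vertex $D_0$ and pairs off the branches at $D_0$. Let $T$ contain one branch from each pair. A nonzero divisor on $T$ with nonnegative square would span, with its conjugate, a positive semidefinite plane. The signature forbids this, so $T$ is negative definite.

Let $Z$ be the $\mathbb Q$-divisor on $T$ such that $D_0+Z$ is orthogonal to every component of $T$. It is effective by the negativity lemma, and $W^2>0$ by the signature. Let $m$ be the absolute value of the determinant of $T$. Then $mZ$ is integral, and computing the determinant of $D$ gives
$$2=m^2W^2=m\,\big(mD_0^2+2(mZ)\cdot D_0\big).$$
So $m$ divides $2$. If $m=2$, the right side is divisible by $4$. Hence $m=1$, and the remaining claims follow. ∎

Every nonconstant $f\in\mathcal P$ has a pole along $D_0$. Indeed, its polar divisor has nonnegative square, so it cannot be supported on $T+\bar T$.

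### The metric at infinity

**Lemma 8.** *At a general point of $D_0$, $G$ is a holomorphic section of $S^2T_Y(-\log D)$.*

*Proof.* The function field is $\operatorname{Frac}\mathcal P$. So there are nonconstant $f_1,f_2\in\mathcal P$ such that the forms $\alpha_i=df_i/f_i$ are a frame of $\Omega_Y^1(\log D)$ at a general point of $D_0$. Suppose that some $F=G(\alpha_i,\alpha_j)$ has a pole along $D_0$.

Choose a finite $\sigma$-invariant set $S\subset D_0$ such that, near each point of $D_0\setminus S$, the divisor $D$ is smooth with local equation $x=0$, the $\alpha_i$ are a frame, and
$$|f_i|\ge1,\qquad|F|\ge c|x|^{-1},\qquad|\Phi|\le C|x|^{-N}.$$
Write $S=S_+\sqcup\sigma S_+$ with $D_0\cap T\subset S_+$. The compact set $T\cup S_+$ is disjoint from its conjugate. Choose a smooth function $\chi:Y\to[-1,1]$ with $\chi\circ\sigma=-\chi$ and $\chi=1$ near $T\cup S_+$.

For large $y_0$, the set $U=\{|\chi|<1,\ u>y_0\}\subset X$ lies in finitely many of the neighbourhoods above. Put $\rho=|\alpha_1|+|\alpha_2|$. By Lemma 4 and (5), there is $\epsilon>0$ such that on $U$
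$$\rho^2\ge|F|\ge ce^{2\epsilon u}.$$
Also $|d\chi|\le C\rho$ on $U$, because $d\chi$ is a bounded combination of the $\alpha_i$ and $\bar\alpha_i$. Lemma 5(4) now gives
$$\int_U(1+u|d\chi|)\,dV\le C\int_U\rho^2\,u\,e^{-\epsilon u}\,dV<\infty.\tag{8}$$

On the other hand, $\chi_y(v)=\chi(yv)$ is odd, so it has mean zero on the connected manifold $SM$. Its differential vanishes where $|\chi_y|=1$. For $y\ge1$, the $L^1$ Poincaré inequality on $SM$ gives
$$\operatorname{vol}(SM)\le\operatorname{vol}\{|\chi_y|<1\}+\int_{SM}|\chi_y|\le C\int_{\{|\chi_y|<1\}}\big(1+y|d\chi|(yv)\big)\,dv.$$
Since $dV=y\,dy\,dv$, integrating over $y>y_0$ contradicts (8). ∎

### The tube is the standard quadric

Let $K=K_Y$. By Lemma 8, the rational section $\det G$ of $-2K$ vanishes to order at least two along $D_0$. It is regular on $X$. Intersecting its divisor with the nef class $W$ gives $-2K\cdot W\ge4$, that is, $(K+W)\cdot W\le0$. But
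$$(K+W)\cdot W=-2+2(K+Z)\cdot Z+4Z\cdot D_0\equiv2\pmod4,$$
because $(K+Z)\cdot Z$ is even. Therefore $(K+W)\cdot W\le-2$.

Successively contract conjugate pairs of $(-1)$-curves in $T+\bar T$, keeping the same notation. This changes neither $X$ nor $W^2$ nor $K\cdot W$. When the process stops, $K$ is nonnegative on every component of $T$, and
$$-2\ge(K+W)\cdot W=(K+D_0)\cdot W=2p_a(D_0)-2+2K\cdot Z+2D_0\cdot Z.$$
Hence $p_a(D_0)=0$ and $Z^2=-D_0\cdot Z=0$. So $Z=0$ and $D_0\cdot T=0$. Since $D$ is connected, $T$ is empty.

Now $D$ is a smooth rational curve with $D^2=2$ and $K\cdot D=-4$. Thus $Y$ is a rational surface with $b_2=2$, that is, a Hirzebruch surface. The divisor $D$ is ample by Nakai's criterion, because $X$ contains no compact curve. The only Hirzebruch surface with an ample class of square $2$ is $\mathbb P^1\times\mathbb P^1$, and the class is $(1,1)$.

So $|D|$ embeds $Y$ as a real quadric in $\mathbb P^3$, with real points but with none at infinity. After a real affine change of coordinates,
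$$X=\{x_1^2+x_2^2+x_3^2=1\}\subset\mathbb C^3,\qquad M=X\cap\mathbb R^3.$$

### Determining the metric

By Lemma 8 and Hartogs' theorem, $G$ is a global section of $S^2T_Y(-\log D)$.

Let $L_i=e_i\times x$ be the rotation fields. They extend to $Y$ and are tangent to $D$. We have $\sum x_iL_i=0$, and $L_1\wedge L_2=x_3\Pi$ together with its cyclic permutations, where $\Pi$ is dual to the round area form. Since $-K\sim2D$, the section $\Pi$ of $\Lambda^2T_Y(-\log D)$ has divisor $D$. So the sections $x_i\Pi$ have no common zero, and
$$0\to\mathcal O(-D)\to\mathcal O^3\to T_Y(-\log D)\to0$$
is exact. Its symmetric square is
$$0\to\mathcal O(-D)^3\to S^2\mathcal O^3\to S^2T_Y(-\log D)\to0.$$
Since $H^1(\mathcal O(-1,-1))=0$, we get $G=\sum a_{ij}L_iL_j$ with constant coefficients, which we may take to be real.

On a covector $p$ at $x\in S^2$, the $L_i$ take the values $\ell=x\times p$, and every $\ell\in\mathbb R^3$ occurs. So $(a_{ij})$ is positive definite. After a rotation,
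$$G=a_1L_1^2+a_2L_2^2+a_3L_3^2,\qquad a_i>0.$$
Along geodesics, $\ell$ obeys Euler's equation $\dot\ell=(a_1\ell_1,a_2\ell_2,a_3\ell_3)\times\ell$.

Suppose that the $a_i$ are distinct, with $a_3$ the middle one. At the equilibrium $\ell=e_3$, the linearization has the positive eigenvalue $\sqrt{(a_2-a_3)(a_3-a_1)}$. The map $\ell$ is a submersion off the zero section, so the differential of the geodesic flow grows exponentially along some orbit.

This is impossible. By (4), $A_v$ grows at most linearly. By (2) and Cauchy–Schwarz, $(h_v^\perp)^2\le t^2(h_v^\perp)'$, so $\|B_v(t)\|\le|t|$. By the Jacobi equation, their derivatives also grow at most polynomially.

Hence two of the $a_i$ coincide. After scaling, $G=G_{\rm round}+cL_3^2$ with $c>-1$. This is the metric $g_c$.

It remains to decide which $c>-1$ satisfy (P). The geodesics of $g_c$ are great circles composed with a uniform rotation about $e_3$. Normalize $|\ell|=1$, and put $\lambda=\ell_3$ with $|\lambda|<1$. Then $\cos r=\sqrt{1-\lambda^2}\cos t$. The normal component of the Killing field $\partial_\phi$ is proportional to $\sin t/\sqrt{1+c\sin^2r}$. So one quotient of independent normal Jacobi fields is
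$$\int\frac{1+c\sin^2r}{\sin^2t}\,dt=-(1+c\lambda^2)\cot t+c(1-\lambda^2)\,t.$$
Up to an affine change of time, $h_v^\perp$ differs from this function by a real Möbius transformation of positive determinant. The function maps the upper half-plane to itself exactly when $c\ge0$; for $c<0$, let $t\to i\infty$. So $c\ge0$ is necessary. For $c\ge0$, the inequalities hold along these geodesics, and along the equator by continuity.

Finally, for $c>0$ the Gauss curvature
$$\frac{1+c+2c\cos^2r}{(1+c\sin^2r)^2}$$
is maximal exactly at the poles. So the isometry group of $g_c$ lies in $O(3)$, as it does for $c=0$. The only fixed-point-free involution in $O(3)$ is the antipodal map. This settles the case of $\mathbb{RP}^2$ and completes the proof. ∎
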